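\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\V}{\operatorname{Vol}}
\newcommand{\SV}{\operatorname{SphVol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\title[Spherical volume and minimal entropy]{Smooth minimizers of spherical volume and a gap for minimal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $n$-manifold of injectivity radius at least $1$ whose curvature differs from $-1$ by a small total amount. We prove that the spherical volume of $M$ is attained by a smooth minimal embedding, and that the Besson-Courtois-Gallot lower bound for the minimal entropy of $M$ is sharp only when $M$ is hyperbolic. In every dimension $n\ge4$ some of these manifolds are not homotopy equivalent to a locally symmetric space. The main tools are a corrected barycenter calibration and a regularity lemma independent of the codimension.
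\end{abstract}
\maketitle

\section{Introduction}

This paper treats the variational problem behind the Besson-Courtois-Gallot theorem on a class of manifolds which need not be locally symmetric. Let $M$ be a closed connected oriented $n$-manifold, $n\ge3$, with fundamental group $\Gamma$ and universal cover $Y$. Put
$$\sigma=(n-1)/2,\qquad \rho=\sqrt n/\sigma,$$
and let $(S,g_S)$ be the sphere of radius $\rho$ in $\ell^2(\Gamma)$. Define
$$\SV(M)=\inf_u\V(M,u^*g_S),\qquad \Ent(M)=\inf_g\Big(\frac{h(g)}{n-1}\Big)^n\V(M,g).$$
Here $u:Y\to S$ runs over equivariant Lipschitz maps, $g$ runs over Riemannian metrics, and $h$ is volume growth entropy. Up to normalization these are the spherical volume and the minimal entropy of $M$. Besson, Courtois and Gallot \cite{BCG91,BCG95} proved that
\begin{equation}\label{bcg}
\Ent(M)\ge\SV(M),
\end{equation}
and that for a hyperbolic manifold both sides equal the volume.

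Call a smooth metric on $M$ \emph{$\delta$-almost hyperbolic} if its injectivity radius is at least $1$ and
$$\int_M\ \sup_{B(x,1)}\big(|\Rm-\Rm_{-1}|+|\nabla\Rm|\big)\,dx\le\delta,$$
where $\Rm_{-1}$ is the tensor of constant curvature $-1$. No bound on volume or diameter is assumed.

\begin{thm}\label{main}
For each $n\ge3$ there is a $\delta>0$ such that the following hold whenever $M$ carries a $\delta$-almost hyperbolic metric.
\begin{enumerate}
\item $\SV(M)$ is the volume of a smooth negatively curved metric on $M$, induced by an equivariant minimal embedding of $Y$ in the sphere of radius $\rho$ of an ultrapower of $\ell^2(\Gamma)$.
\item $\Ent(M)=\SV(M)$ if and only if $M$ admits a hyperbolic metric.
\end{enumerate}
For each $n\ge4$ there are such manifolds which are not homotopy equivalent to any locally symmetric space.
\end{thm}

\noindent The theorem rests on a description of all minimizing sequences. By a \emph{fundamental cycle} we mean a compactly supported integral cycle in $S/\Gamma$ representing the fundamental class of $M$. Mass is denoted by $\M$.

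\begin{prop}\label{compactness}
For $n\ge3$ and $\varepsilon>0$ there is a $\delta>0$ with the following property. If $M$ is $\delta$-almost hyperbolic, then every fundamental cycle has mass at least $\SV(M)$. If $T_j$ are fundamental cycles with $\M(T_j)\to\SV(M)$, then along a subsequence
$$T_j=(u_j)_\#[M]+T_j'+\partial R_j,\qquad \M(T_j')+\M(R_j)\to0,$$
where $u_j:Y\to S$ are equivariant $C^1$ embeddings. Their ultralimit $u$ is a smooth minimal embedding. The metrics $u_j^*g_S$ converge uniformly to $g_*=u^*g_S$, which has volume $\SV(M)$ and sectional curvature within $\varepsilon$ of $-1$.
\end{prop}

Song calls limits of minimizing sequences \emph{spherical Plateau solutions}. He identified them for rank one manifolds and for $3$-manifolds \cite{So1}, and Jang did so for products of rank one spaces of dimension at least three \cite{Ja}. In each of these cases the solution is locally symmetric. For a general negatively curved $M$, Song constructed a mass minimizing solution in an ultralimit of $S/\Gamma$ \cite{So2}. The method of \cite{ADS} makes it smooth on a dense open set, but does not determine its topology. Theorem \ref{main} appears to give the first smooth solutions which are not locally symmetric.

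Song also conjectured that every closed negatively curved manifold has an equivariant indecomposable minimal surface in the sphere of a representation weakly equivalent to the regular one \cite[Conj.1.2]{So2}. Theorem \ref{main} confirms this for almost hyperbolic manifolds. Indeed the span of $u(Y)$ is weakly contained in the regular representation, and torsion-free nonelementary hyperbolic groups are $C^*$-simple \cite{dlH}.

Inequality \eqref{bcg} is one link in the chain of invariants surveyed in \cite{Ko}, and we know of no published example where it is strict. Storm extended the Besson-Courtois-Gallot inequality and its rigidity case to Alexandrov spaces \cite{St}. Our gap is not closed by admitting these singular competitors.

\begin{thm}\label{gap}
Let $M$ be as in Theorem \ref{main}, and suppose it admits no hyperbolic metric. There is a constant $c_M>1$ such that
$$h(\widetilde Z)^n\,\V(Z)\ge c_M\,(n-1)^n\,\SV(M)$$
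for every closed oriented $n$-dimensional Alexandrov space $Z$, with any lower curvature bound, which has a Lipschitz map of degree one to $M$.
\end{thm}

\noindent Here degree is understood through the fundamental current of $Z$, which has multiplicity one and no boundary \cite[Thm.4.1]{JPRSS}.

We do not prove that $g_*$ is independent of the minimizing sequence. Nor do our methods treat negatively curved manifolds which are far from hyperbolic, or the entropy conjecture in higher rank.

\section{Preliminaries}

Throughout, $C$ and $c$ denote positive constants depending only on $n$, unless we say otherwise.

\subsection{Currents}\label{currents}
See \cite{AK} and \cite[Sec.1]{So1}. Give $Q=S/\Gamma$ the quotient of the norm distance. When $\Gamma$ is torsion-free, $Q$ is complete and locally isometric to $S$. An integer rectifiable $n$-current $T$ in $Q$ has an oriented tangent plane $P$ almost everywhere. Its mass measure $\|T\|$ is Hausdorff measure times an integer multiplicity, and $T(\Omega)=\int\Omega(P)\,d\|T\|$ for a bounded continuous form $\Omega$.

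Mass is weakly lower semicontinuous. Integer rectifiable currents are complete in the mass norm, and such a current is integral if its boundary has finite mass \cite[Thm.8.6]{AK}. Let $T$ be a cycle, and let $\phi_t$ be the flow of a bounded Lipschitz $C^1$ vector field $X$ supported in a small ball. The area and homotopy formulas give
\begin{equation}\label{flow}
\begin{gathered}
\frac{d}{dt}\Big|_{0}\M(\phi_{t\#}T)=\int\operatorname{div}_PX\,d\|T\|,\\
\phi_{t\#}T-T=\partial R_t,\qquad\M(R_t)\le|t|\int|X|\,d\|T\|+o(t),
\end{gathered}
\end{equation}
with $R_t$ supported in the same ball.

We also use Ekeland's principle \cite{Ek}. If $f$ is lower semicontinuous and bounded below on a complete metric space, and $f(x)\le\inf f+\eta^2$, then some $y$ satisfies $d(x,y)\le\eta$, $f(y)\le f(x)$, and $f(y)\le f(z)+\eta\,d(y,z)$ for all $z$.

\subsection{A regularity lemma}
Let $m$ be an $n$-rectifiable measure with integer multiplicity in a Hilbert space. We say $m$ has mean curvature at most $\Lambda$ in a ball if $|\int\operatorname{div}_PX\,dm|\le\Lambda\int|X|\,dm$ for all $X$ as above supported in that ball. Let $\omega_n$ be the volume of the Euclidean unit ball.

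We need Allard's theorem \cite{Al} in infinite codimension. For minimizing currents a version is in \cite{ADS}. As our currents will not minimize, we give a proof. The use of weighted monotonicity is inspired by \cite{DGS}, and that of second moments by \cite{Pr}.

\begin{lem}\label{allard}
There are $\eta_0,c_0>0$, depending only on $n$, with the following property. Suppose that $p\in\spt m$, that $m$ has mean curvature at most $\eta_0$ in $B(p,2)$, and that $m(B(q,1))\le(1+\eta_0)\omega_n$ for all $q\in\spt m\cap B(p,1)$. Then in $B(p,c_0)$ the measure $m$ has multiplicity one, and its support is the graph, over its tangent plane at $p$, of a function of $C^{1,1/2}$ norm at most $1/10$.
\end{lem}

\begin{proof}
Write $\eta=\eta_0$, and let $q\in\spt m\cap B(p,1)$ and $s\le1$. The usual monotonicity of $e^{\eta s}s^{-n}m(B(q,s))$ shows that the density at $q$ is at least $1$, and that
\begin{equation}\label{density}
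m(B(q,s))=(1+O(\eta))\,\omega_ns^n .
\end{equation}
In particular the multiplicity is one.

Let $\ell$ be an affine function with $|\nabla\ell|\le1$, nonnegative on the part of the support under consideration. Put $I(s)=\int_{B(q,s)}\ell\,dm$. Testing with radial cutoffs of $\ell(z)(z-q)$ gives
$$sI'\ge nI-\eta sI+\int_{B(q,s)}\langle\nabla_P\ell,z-q\rangle\,dm.$$
Testing with $\frac12(s^2-|z-q|^2)_+\nabla\ell$ bounds the last integral by $C\eta s^{n+2}$ in absolute value. Hence $e^{\eta s}s^{-n}I(s)+C\eta s^2$ is nondecreasing.

Fix a smooth nonincreasing function $k$, constant near $0$ and supported in $[0,1)$, with $\int_{\mathbb R^n}k(|z|)\,dz=1$. Now let $\ell$ have either sign, with $|\ell|\le b$ on $\spt m\cap B(q,s)$. Apply the monotonicity to $b\pm\ell$, use \eqref{density}, and average over radii. This gives
\begin{equation}\label{mean}
\Big|\ell(q)-s^{-n}\int\ell(z)\,k\big(|z-q|/s\big)\,dm(z)\Big|\le C\eta\,(b+s^2).
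\end{equation}
By duality the same holds for Hilbert space valued affine maps. As a function of $q$, the normalized integral in \eqref{mean} is smooth on the Hilbert space.

We first find an approximating plane at a point $p'\in\spt m\cap B(p,1/2)$. Take $\ell(z)=z-p'$ and $s=1/4$. The derivative $D$ of the normalized integral at $p'$ is a positive multiple of
$$\int(z-p')\otimes(z-p')\,\frac{-k'(|z-p'|/s)}{|z-p'|}\,dm(z).$$
It is a nonnegative operator, of trace $n+O(\eta)$ by \eqref{density}. Taylor's formula and \eqref{mean} give $|(I-D)(q-p')|\le C(\eta+|q-p'|^2)$ for nearby $q\in\spt m$. At most $n$ eigenvalues of $D$ exceed $(2n+1)/(2n+2)$. Therefore $\spt m\cap B(p',\sqrt\eta)$ lies within $C\eta$ of an $n$-plane through $p'$.

Next suppose $\spt m\cap B(p',2s)$ lies within $\epsilon s$ of an $n$-plane $\Pi$ through $p'$. Let $\ell(z)$ and $\pi(z)$ be the normal and tangential components of $z-p'$, and let $\Psi(q)$ be the normalized integral in \eqref{mean}. On $B(p',s)$ we have $|D\Psi|\le C\epsilon$ and $|D^2\Psi|\le C\epsilon/s$. So for $\lambda<1/2$ and $q\in\spt m\cap B(p',2\lambda s)$,
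$$|\ell(q)-D\Psi(p')\pi(q)|\le C(\eta+\lambda^2+\epsilon)\,\epsilon s+C\eta s^2 .$$
Fix $\lambda$ small, and then take $\eta$ and $\epsilon$ small. The graph of $D\Psi(p')|_\Pi$ then approximates the support at scale $\lambda s$, with $\epsilon$ replaced by $\frac12\sqrt\lambda\,\epsilon+C\eta s$. By iteration we may take $\epsilon=C\eta^{1/4}s^{1/2}$ at every scale $s\le\sqrt\eta/2$.

Two planes approximating the support in the same ball make an angle $O(\epsilon)$. For if the angle is $\theta\gg\epsilon$, the support lies within $C\epsilon s/\theta$ of an $(n-1)$-plane. By \eqref{density} its measure is then at most $C\epsilon s^n/\theta$, contradicting the lower bound in \eqref{density}.

Thus the support has tangent planes, which vary in a $\frac12$-H\"older manner. Near $p$ it is a graph of small slope over a closed subset of the tangent plane at $p$. If this subset omitted a point near $p$, some ball in its complement would touch it. At the corresponding point of the support the density would be at most $\frac12+C\sqrt\eta<1$, which is impossible.
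\end{proof}

\subsection{Busemann functions and barycenters}\label{bary}
Let $g$ be $\delta$-almost hyperbolic with $\delta$ small. Unit balls have volume at least $c$ \cite{Cr}, so $|\Rm-\Rm_{-1}|+|\nabla\Rm|\le C\delta$ everywhere. Choose a maximal $\frac18$-separated set $\{x_i\}$ in $M$, and let $e_i$ be the supremum of this quantity on $B(x_i,\frac14)$. Put $\chi=\sum e_i\,\beta(d(x_i,\cdot))^2$, where the cutoff $\beta$ equals $1$ on $[0,\frac14]$ and vanishes beyond $\frac12$. Then
$$|\Rm-\Rm_{-1}|+|\nabla\Rm|\le\chi\le C\delta,\qquad|\nabla\chi|^2\le C\delta\chi,\qquad\int_M\chi\le C\delta .$$

For $\xi\in\partial Y$ let $v=v_\xi(x)$ and $U=U_\xi(x)$ be the gradient and Hessian of the Busemann function. They are smooth in $x$, with derivatives continuous in $\xi$. Let $\gamma$ be the ray from $x$ to $\xi$, and set
$$\tau(x,\xi)=\int_0^\infty e^{-t}\chi(\gamma(t))\,dt\le C\delta .$$
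With gradients taken in $x$, we have
\begin{equation}\label{tau}
\|U-(I-v\otimes v)\|\le\tau,\qquad\langle\nabla\tau,v\rangle=\chi-\tau,\qquad|\nabla\tau|^2\le C\delta\tau .
\end{equation}
Indeed, along $\gamma$ the bounded tensor $E=U-I$ on $v^\perp$ solves $E'=2E+E^2+(R+I)$, where $R$ is the Jacobi operator. Hence $\|E\|'\ge\|E\|-\chi$, which gives the first claim. The second follows by differentiating along $\gamma$. The third follows from Cauchy-Schwarz, since $x\mapsto\gamma(t)$ is $1$-Lipschitz.

We recall the barycenter map of \cite{BCG95}. Fix a visual probability measure $\nu$ on $\partial Y$. For $p\in S$ and $w\in\ell^2(\Gamma)$ put
$$\mu_{p,w}=\rho^{-2}\sum_{\gamma\in\Gamma}p(\gamma)w(\gamma)\,\gamma_*\nu,\qquad\mu_p=\mu_{p,p}.$$
There is a unique point $x=F(p)$ with $\int v_\xi(x)\,d\mu_p=0$. The map $F:S\to Y$ is smooth and equivariant, and we use the same letter for the induced map $Q\to M$. A fundamental cycle satisfies $F_\#T=[M]$, and this is the only property of it that we use. At $x=F(p)$ put
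$$H=\int v\otimes v\,d\mu_p,\qquad K=\int U\,d\mu_p,\qquad a(p)=|H-I/n| .$$

Let $P$ be an oriented $n$-plane tangent to $S$ at $p$, and let $A=dF|_P$. For $w\in P$ write $2\mu_{p,w}=s(w)\mu_p$. By Cauchy-Schwarz, $\|s(w)\|_{L^2(\mu_p)}\le2|w|/\rho$. Consequently every bounded $V:\partial Y\to T_xY$ satisfies
\begin{equation}\label{cs}
\Big|\det\int V\otimes s\,d\mu_p\Big|\le(2/\rho)^n\det\Big(\int V\otimes V\,d\mu_p\Big)^{1/2}.
\end{equation}
Differentiating the equation for $F$ gives $A=-K^{-1}\int v\otimes s\,d\mu_p$. Since $n\ge3$ and $\tr H=1$, \cite[App.B]{BCG95} gives
\begin{equation}\label{algebra}
(2/\rho)^n(\det H)^{1/2}\le(1-ca^2)\det(I-H).
\end{equation}
As $K\ge(1-C\delta)(I-H)$, it follows that
\begin{equation}\label{jac}
|\det A|\le(1+C\delta)(1-ca^2).
\end{equation}
Where $a$ is small we also have
\begin{equation}\label{lip}
K=\tfrac{n-1}{n}I+O(a+\delta),\qquad\|dF\|\le1+C(a+\delta),\qquad|da|\le C .
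\end{equation}

\subsection{Examples}
The following construction varies that of Gromov and Thurston \cite{GT}. As in the work of Hamenst\"adt and J\"ackel \cite{HJ}, which extends the Einstein metrics of Fine and Premoselli \cite{FP}, separability is used to keep the singular locus fixed.

\begin{lem}\label{examples}
For $n\ge4$ and $\delta>0$ there is a closed oriented $\delta$-almost hyperbolic $n$-manifold which is not homotopy equivalent to a locally symmetric space.
\end{lem}

\begin{proof}
Realize $\HH^n$ by the form $x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$. Let $G$ be a torsion-free subgroup of finite index in its group of orientation preserving isometries over $\mathbb Z[\sqrt2]$. We may assume the closed manifold $\HH^n/G$ has injectivity radius at least $100$. For a small rational $t\ne0$ consider the hyperplanes $P_1=\{x_1=0\}$ and $P_2=\{x_2=tx_1\}$, and put $P_0=P_1\cap P_2$. The subgroup $G_i$ fixing a normal vector of $P_i$ is cocompact on $P_i$. The group $G_0=G_1\cap G_2$ and the closed manifold $\Sigma=P_0/G_0$ do not depend on $t$.

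Geometrically finite subgroups of $G$ are separable \cite{BHW}. So there are finite index subgroups $G_i'\subset G_i$ containing $G_0$ such that $\Sigma$ embeds in $V_i=P_i/G_i'$ with as wide a collar as we like. For wide enough collars, the convex combination theorem \cite{BC} shows that $G'=\langle G_1',G_2'\rangle$ is convex cocompact, and that the $100$-neighborhood of $V_1\cup_\Sigma V_2$ embeds in $\HH^n/G'$. Since $G'$ is separable, this neighborhood embeds in a finite cover $N$ of $\HH^n/G$.

Cut $N$ along $V_1\cup V_2$. The result is a manifold $W$, possibly disconnected, with faces of two types and four corners isometric to $\Sigma$. Glue four copies of $W$, indexed by $(\mathbb Z/2)^2$, reflecting by the $i$th generator across the faces of type $i$. We obtain a closed oriented hyperbolic cone manifold, with angles $2\pi\alpha=2\pi\pm4\arctan t$ along four copies of $\Sigma$. Near each copy use the metric
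$$dr^2+\big(1+(\alpha-1)\beta(r)\big)^2\sinh^2r\,d\theta^2+\cosh^2r\,g_\Sigma ,$$
where $\beta=0$ near $0$ and $\beta=1$ for $r\ge1$. The curvature error and its derivative are $O(|t|)$, and are supported in the unit tubes. Every ball of radius $2$ lifts isometrically to $\HH^n$ or to the universal cover of this negatively curved model. Hence all components are $C|t|\V(\Sigma)$-almost hyperbolic.

Suppose every component is homotopy equivalent to a locally symmetric space. Let $W_0$ be a component of $W$, let $\Delta=\pi_1W_0$, and let $M$ be a component containing a copy of $W_0$. The universal cover $D$ of $W_0$ is a chamber in $Y$ for a right-angled Coxeter group \cite{Da}. This group and $\Delta$ generate a finite extension of $\Gamma$. Since $\Gamma$ is word hyperbolic, the symmetric space has rank one, and by Mostow rigidity the extension acts on it isometrically. Each reflection fixes a sphere of codimension one at infinity. So the space is $\HH^n$, and each wall of $Y$ determines a hyperplane in it.

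The walls of $Y$ are isometric to $\HH^{n-1}$ and have cocompact stabilizers. As $n-1\ge3$, Mostow rigidity extends the boundary map to an equivariant isometry from each wall to its hyperplane. These isometries agree on intersections of walls, because they agree at infinity. Two hyperplanes coming from faces of $D$ cross exactly when the faces meet, and then they are orthogonal because the reflections commute. They therefore bound a right-angled polyhedron $D'$, and we obtain a $\Delta$-equivariant homeomorphism $\partial D\to\partial D'$ which is isometric on faces. Since $D'$ is a chamber for the reflection group, $D'/\Delta$ is compact. Since $D$ and $D'$ are contractible, the boundary map extends to a homotopy equivalence $W_0\to D'/\Delta$.

Glue the manifolds $D'/\Delta$ in the pattern which reassembles $N$ from $W$. This produces a closed hyperbolic manifold $N'$ and a homotopy equivalence $N\to N'$ carrying $V_1$ and $V_2$ to orthogonal totally geodesic hypersurfaces. Mostow rigidity now makes $P_1$ orthogonal to $P_2$, contradicting $t\ne0$.
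\end{proof}

\section{The Proof}

We begin with Proposition \ref{compactness}. Fix a $\delta$-almost hyperbolic metric $g$ on $M$, with $\delta$ small in terms of $n$. The first two lemmas bound the spherical volume from both sides. What matters is that their errors do not grow with $\V(M,g)$.

\begin{lem}\label{upper}
$\SV(M)\le\V(M,g)+C\delta$.
\end{lem}

\begin{proof}
Write the volume element of $Y$ in polar coordinates about $y$ as $J(y,z)\,dr\,d\theta$, where $d\theta$ is the round probability measure. Let $\gamma$ be the ray from $y$ through $z$, let $d=d(y,z)\ge1$, and put $\tau_1=\int_0^\infty e^{-t/2}\chi(\gamma(t))\,dt$. We claim that
\begin{equation}\label{polar}
|\nabla_y\log J-(n-1)\nabla_yd|\le C(\tau_1+e^{-d}).
\end{equation}
Since $J$ is symmetric, the radial derivative is the mean curvature at $y$ of the sphere about $z$. It is estimated by the Riccati equation as in \eqref{tau}.

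Now move $y$ perpendicularly to $\gamma$ at unit speed, keeping $z$ fixed. The length is stationary, and the variation field and its derivative are $O(e^{-t/2})$. Choose parallel normal frames along the varied geodesics which turn at $z$ no faster than the geodesics do. Their covariant derivative in the direction of the variation is then $O(e^{-t/2})$. So the matrix of the Jacobi operator varies by $\dot R(t)=O(e^{-t/2}\chi(\gamma(t)))$. The variation of $\log J$ is $-\int_0^d\tr(\mathcal G(t,t)\dot R(t))\,dt$, where $\mathcal G$ is the Dirichlet Green matrix of the Jacobi equation. This matrix is bounded because the curvature is at most $-1/4$. Thus \eqref{polar} holds.

Take a smooth function $f$ supported in $[1,2]$ with $\int f^2=1$. For large $L$ put
$$w_y(z)=\rho\,L^{-1/2}f(d/L)\,J(y,z)^{-1/2}.$$
This is an equivariant map to the sphere of radius $\rho$ in $L^2(Y)$. By \eqref{polar}, the trace of its induced metric at $y$ is at most $n+C\int\tau_1\,d\theta$, plus an error tending uniformly to $0$ as $L\to\infty$. Taking $L^2$ norms over the translates of a fundamental domain gives a map to $S$ with no larger induced metric. By the arithmetic-geometric mean inequality, its Jacobian is at most $1+C\int\tau_1\,d\theta$, up to a similar error. Finally $\int_M\int\tau_1\,d\theta=2\int_M\chi$, by invariance of the Liouville measure.
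\end{proof}

Estimate \eqref{jac} alone gives a lower bound with error $C\delta\V(M,g)$, which is too large. We improve it by adding an exact form to $F^*\vol$. Let $a_0$ be a small constant, chosen in the next proof, and put $Q_0=\{a\le a_0\}\subset Q$. Take a smooth cutoff $\beta(p)$, a function of $a(p)$, which equals $1$ for $a\le a_0/2$ and $0$ for $a\ge3a_0/4$. Define a vector field $X$ along $F$ and an $(n-1)$-form $\alpha$ on $Q$ by
$$X(p)=\beta(p)\int\tau v\,d\mu_p,\qquad\alpha=\vol(X,dF(\cdot),\dots,dF(\cdot)).$$

\begin{lem}\label{calibration}
There are constants $a_0$ and $\kappa$, depending only on $n$, such that the form
$$\Omega=(1-4\kappa\,\chi\circ F)\,F^*\vol+\kappa\,d\alpha$$
satisfies $\Omega(P)\le1$ and $|\Omega(P)-\det A|\le C\delta$ on every oriented tangent $n$-plane $P$.
\end{lem}

\begin{proof}
Let $A'=\nabla X|_P$. Then $d\alpha(P)$ is the derivative of $\det(A+tA')$ at $t=0$. By \eqref{tau} and \eqref{lip}, $|A'|\le C\delta$, which proves the second assertion. In view of \eqref{jac}, the first follows if $a\ge a_0/2$ or $\det A\le1/2$. So assume $a<a_0/2$ and $\det A>1/2$.

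All integrals below are taken against $\mu_p$. Put
$$\bar\tau=\int\tau,\qquad L=\int\nabla(\tau v),\qquad H_\tau=\int\tau\,v\otimes v,\qquad G=K^{-1}HK^{-1}.$$
Then $A'=LA+\int\tau v\otimes s$. By \eqref{tau},
$$|L|^2+|A'|^2+\int\tau^2\le C\delta\bar\tau,\qquad\tr L=\chi+(n-2)\bar\tau+O(\delta\bar\tau).$$
Moreover
$$A+\kappa A'=-\int V\otimes s,\qquad V=K^{-1}v+\kappa\,(LK^{-1}v-\tau v).$$
Concavity of $\log\det$ at $G$ gives
$$\tfrac12\log\det\int V\otimes V\le\tfrac12\log\det G+\kappa\big(\tr L-\tr(H^{-1}KH_\tau)\big)+C\kappa^2\delta\bar\tau .$$
Here $H^{-1}K=(n-1)I+O(a+\delta)$ and $\tr H_\tau=\bar\tau$. If $a_0$ is small enough, the expression in large parentheses is therefore at most $\chi-\bar\tau/2$. Since $\|K-(I-H)\|\le\bar\tau$, inequality \eqref{algebra} gives $(2/\rho)^n(\det G)^{1/2}\le1+C_1\bar\tau$, with $C_1=C_1(n)$.

Take $\kappa=2C_1+4$. Then \eqref{cs} yields
$$\det(A+\kappa A')\le\exp(\kappa\chi-2\bar\tau+C\delta\bar\tau)\le1+2\kappa\chi-\bar\tau .$$
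The left side differs from $\det A+\kappa\,d\alpha(P)$ by at most $C|A'|^2\le C\delta\bar\tau$. Hence
$$\Omega(P)\le1+2\kappa\chi-4\kappa\chi\det A\le1.\qedhere$$
\end{proof}

Let $\mathcal C$ be the set of cycles $T+\partial R$, where $T$ is a fundamental cycle and $R$ is an integral current supported in $Q_0$. Let $\mathcal V$ be the infimum of mass on $\mathcal C$. Equivariant Lipschitz maps define fundamental cycles, so $\mathcal V\le\SV(M)$. The map $F$ is Lipschitz on $Q_0$ and on compact sets, and $\alpha$ has Lipschitz coefficients supported in $Q_0$. Hence
\begin{equation}\label{period}
T(\Omega)=\V(M,g)-4\kappa\int_M\chi\qquad\text{for all }T\in\mathcal C .
\end{equation}

In the next lemma and its proof, $o(1)$ denotes a quantity depending only on $n$ and $\delta$, and tending to $0$ with $\delta$.

\begin{lem}\label{replace}
Let $T\in\mathcal C$ and $\M(T)\le\mathcal V+\eta^2$, with $0<\eta^2\le\delta$. Then
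$$T=u_\#[M]+T'+\partial R,\qquad\M(R)\le\eta,\qquad\V(u^*g_S)+\M(T')\le\M(T),$$
where $u:Y\to S$ is an equivariant embedding with the following properties.
\begin{enumerate}
\item $F\circ u=\mathrm{id}$, $a\circ u=o(1)$, and $u^*g_S=(1+o(1))g$.
\item In balls of radius $c$, the image of $u$ is a graph over its tangent plane, of $C^{1,1/2}$ norm at most $C$.
\item The image of $u$ has mean curvature at most $\eta$ with respect to vector fields tangent to $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Ekeland's principle to $R\mapsto\M(T-\partial R)$, on the integer rectifiable currents supported in $Q_0$ with the mass distance. We get $T_1=T-\partial R\in\mathcal C$ with $\M(R)\le\eta$ and $\M(T_1)\le\M(T)$. By \eqref{flow}, $T_1$ has mean curvature at most $\eta$ in the interior of $Q_0$.

By \eqref{lip} and the bound on the injectivity radius, there is an $r_0=r_0(n)$ such that, if $a(p)\le a_0/2$, the ball $B(p,r_0)$ lies inside $Q_0$ and lifts isometrically to $S$. The tangential part of an ambient vector field $\zeta$ has divergence $\operatorname{div}_P\zeta-\sigma^2\langle\zeta,q\rangle$ at $q\in S$. So in such a ball $\|T_1\|$ has mean curvature at most $C$ in $\ell^2(\Gamma)$. If $p\in\spt T_1$, monotonicity gives
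\begin{equation}\label{lower}
\|T_1\|(B(p,r))\ge cr^n\qquad(r\le r_0).
\end{equation}

Lemma \ref{upper} and \eqref{period} give $\int(1-\Omega(P))\,d\|T_1\|\le C\delta$. Call a point \emph{good} if its tangent plane has $\det A\ge1-\sqrt\delta$. By Lemma \ref{calibration}, the other points have total mass at most $C\sqrt\delta$. By \eqref{jac}, $a=o(1)$ at good points.

Let $\K=\spt T_1\cap\{a\le a_0/2\}$. By \eqref{lower}, each point of $\K$ is within $o(1)$ of a good point. Thus $a=o(1)$ on $\K$, and $\K$ is at distance at least $c$ from the rest of the support. It is compact, again by \eqref{lower}. So the restriction $T_0$ of $T_1$ to $\K$ is a cycle, and $T'=T_1-T_0$ has mass at most $C\sqrt\delta$. If $F_\#T_0=d\,[M]$, then $T_0(\Omega)=d\,T_1(\Omega)$. Since $T_1(\Omega)\ge c$, we must have $d=1$.

Almost every fiber of $F|_\K$ therefore has exactly one more positive point than negative points, counted with multiplicity. Negative points are not good. For a Borel set $E\subset\K$ the area formula now gives
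$$\|T_0\|(E)\le(1+o(1))\V(F(E))+o(1).$$
By \eqref{lip}, $F$ maps a ball of radius $r\le r_0$ centered on $\K$ into a ball of radius $(1+Cr+o(1))r$. Hence
$$\|T_0\|(B(p,r))\le(1+Cr+o(1))\,\omega_nr^n+o(1)\qquad(p\in\K).$$
Fix $r$ small in terms of $n$, and then take $\delta$ small. After rescaling, Lemma \ref{allard} applies at every point of $\K$. So $\K$ is a closed $C^{1,1/2}$ submanifold with the charts required in (2). The cycle $T_0$ has multiplicity one on it and orients it.

On $\K$ we have $A=-\frac{n}{n-1}\int v\otimes s\,d\mu_p+o(1)$. The determinant of the main term is a $C$-Lipschitz function of $(p,P)$. Every point of $\K$ is within $o(1)$ of a good point, so (2) gives $\det A\ge1-o(1)$ everywhere on $\K$. Since $\|dF\|\le1+o(1)$, the map $A$ is within $o(1)$ of an orientation preserving isometry. Thus $F|_\K$ is a covering of degree one. Its inverse lifts to the required map $u$.
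\end{proof}

\begin{proof}[Proof of Proposition \ref{compactness}]
Lemma \ref{replace} gives $\SV(M)\le\mathcal V+\eta^2$ for all small $\eta$. So $\mathcal V=\SV(M)$, proving the first assertion. Apply the lemma to the cycles $T_j$ with $\eta_j\to0$. Since $\V(u_j^*g_S)\ge\SV(M)$, we get $\M(T_j')\to0$ and $\V(u_j^*g_S)\to\SV(M)$.

For fixed $M$ the second derivatives of $F$ are bounded on $Q_0$. So the maps $u_j$ are uniformly bounded in $C^{1,1/2}$. Pass to a subsequence along which the metrics $u_j^*g_S$ converge uniformly to some $g_*$. The ultralimit $u$ of the $u_j$ is an equivariant $C^{1,1/2}$ map with the same graph charts, and it induces $g_*$.

Let $e_j$ be unit vectors, and let $\zeta$ be a test function with small support in $Y$. Apply property (3) to the tangential part of $(\zeta\circ F)e_j$, cut off away from the image of $u_j$. With $\varphi_j=\langle u_j,e_j\rangle$, and integrals taken in the metric $u_j^*g_S$, we find
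$$\Big|\int\big(\langle\nabla\zeta,\nabla\varphi_j\rangle-\sigma^2\zeta\varphi_j\big)\Big|\le\eta_j\int|\zeta| .$$
So every coordinate function $\varphi$ of $u$ satisfies $\Delta_{g_*}\varphi=-\sigma^2\varphi$ weakly. As $\sigma^2=n/\rho^2$, this says that $u$ is minimal.

The coordinates $z^i$ of a graph chart are themselves coordinate functions of $u$. In such a chart the equation therefore becomes
$$g_*^{ik}\partial_i\partial_k\varphi=\sigma^2(z^i\partial_i\varphi-\varphi).$$
To justify this for weak solutions, solve the Dirichlet problem for this equation on a small ball and use uniqueness of weak solutions. Schauder estimates hold uniformly over all unit coordinate functions. They improve a $C^{k,1/2}$ bound on the graph to a $C^{k+1,1/2}$ bound on a smaller ball. Thus the image of $u$ is smooth, with bounds depending only on $n$ and $k$.

The measures $\mu_{p,w}$ pass to the ultrapower by weak limits. The implicit function theorem then defines a smooth barycenter map near each point $u(x)$, which is a left inverse of $u$. Hence $u$ is smooth. Since $x$ is the unique barycenter of $\mu_{u(x)}$, it is an embedding.

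Finally, suppose the curvature assertion fails along a sequence of manifolds with $\delta\to0$. The metrics $g_*$ subconverge smoothly in graph charts. By property (1), the limit is locally isometric to $\HH^n$ as a metric space. It therefore has curvature $-1$, a contradiction.
\end{proof}

We can now prove the two theorems. The point is that a map built from distance functions obeys a bound in each coordinate separately, and this bound survives in the limit.

\begin{proof}[Proof of Theorem \ref{gap}]
Let $f:Z\to M$ have degree one. It is onto on fundamental groups, so the pullback $\hat Z$ of $Y$ is a connected $\Gamma$-cover of $Z$. Rescale $Z$ so that its entropy is slightly less than $n-1$. Fix $o\in\hat Z$, and let $w(z)\in S$ be the positive multiple of the square summable function $\gamma\mapsto e^{-\sigma d(z,\gamma o)}$. The map $w$ is Lipschitz and equivariant. Since $F\circ w$ is homotopic to $f$ along geodesics, $T=w_\#[Z]$ is a fundamental cycle.

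At almost every point the tangent space of $Z$ is Euclidean, and
$$dw(\gamma)=w(\gamma)\,(s_\gamma-\bar s),\qquad|s_\gamma|\le\sigma,\qquad\bar s=\rho^{-2}\sum_\gamma w(\gamma)^2s_\gamma .$$
The trace of $w^*g_S$ is thus at most $n-\rho^2|\bar s|^2$, and the Jacobian of $w$ is at most $1$. So $\SV(M)\le\M(T)\le\V(Z)$.

If the theorem is false, we obtain spaces $Z_j$ and cycles $T_j$ with $\V(Z_j)\to\SV(M)$. Off a set whose volume tends to zero, the Jacobian of $w_j$ tends to $1$. There $dw_j$ tends to an isometry and $\bar s$ tends to $0$. Define
$$\N(p,P)=\sup\big\{\,\big\|(\,|e|-\sigma p\,)_+\big\|\ :\ e\in P,\ \|e\|=1\,\big\},$$
where the absolute value and positive part are taken coordinatewise in $\ell^2(\Gamma)$. This function is bounded, Lipschitz and $\Gamma$-invariant, and we have shown that
\begin{equation}\label{defect}
\int\N\,d\|T_j\|\to0 .
\end{equation}

Let $u_j$, $u$ and $g_*$ be given by Proposition \ref{compactness}, and put $T_j^0=(u_j)_\#[M]$. We transfer \eqref{defect} to $T_j^0$. In this step constants may depend on $M$.

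Fix a small $r>0$. Choose finitely many Lipschitz functions $\psi_i:M\to[0,1]$, with disjoint supports contained in balls $B(x_i,r)$, such that $\int(1-\sum\psi_i)\,d\vol_{g_*}\le r$. Let $\pi_{ij}$ be orthogonal projection to the oriented tangent plane $P_{ij}$ of $u_j$ at $x_i$. Let $\beta_{ij}$ be a radial cutoff about $u_j(x_i)$, equal to $1$ up to radius $3r$ and to $0$ beyond $4r$. On $Q$ put
$$\zeta_{ij}=(\psi_i\circ F)\,\beta_{ij}\,\pi_{ij}^*\vol,\qquad\zeta_j=\sum_i\zeta_{ij},\qquad\zeta_j'=\sum_i\N(u_j(x_i),P_{ij})\,\zeta_{ij}.$$
For fixed $r$ these forms and their differentials are bounded independently of $j$. So $T_j-T_j^0$ tends to zero on $\zeta_j$ and on $\zeta_j'$.

We have $\zeta_j\le1$ on every plane, and $\liminf T_j^0(\zeta_j)\ge\SV(M)-Cr$ by the uniform $C^{1,1/2}$ bound. Hence $\limsup\int(1-\zeta_j(P))\,d\|T_j\|\le Cr$. Wherever $\zeta_{ij}(P)>0$, the unit $n$-vectors satisfy $|P-P_{ij}|^2\le2(1-\zeta_j(P))$. Thus everywhere
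$$\zeta_j'(P)\le\N(p,P)+Cr+C(1-\zeta_j(P))^{1/2}.$$
With \eqref{defect} this gives $\limsup T_j(\zeta_j')\le C\sqrt r$. On the other hand $T_j^0(\zeta_j')\ge\int\N\,d\|T_j^0\|-C\sqrt r$. Since $r$ is arbitrary, $\int\N\,d\|T_j^0\|\to0$. By equicontinuity, $\N$ tends to $0$ uniformly on the tangent planes of $u_j$.

As a Banach lattice, an ultrapower of $\ell^2(\Gamma)$ is the $L^2$ space of some measure \cite{He}. The range of $u$ is separable, so we may assume the measure is $\sigma$-finite. Write $u(x)(\omega)=\varphi_\omega(x)$. By Fubini's theorem and the Sobolev embedding, almost every $\varphi_\omega$ can be taken smooth. In the metric $g_*$ it satisfies
$$\Delta\varphi_\omega=-\sigma^2\varphi_\omega,\qquad|\nabla\varphi_\omega|\le\sigma\varphi_\omega,$$
the inequality being the vanishing of $\N$. But at every point
$$\int|\nabla\varphi_\omega|^2\,d\omega=n=\sigma^2\rho^2=\sigma^2\int\varphi_\omega^2\,d\omega .$$
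So for almost every $\omega$ the inequality is an equality on a countable dense set, hence everywhere. Choose such a $\varphi_\omega$ which is not identically zero. It is positive, and $b=-\sigma^{-1}\log\varphi_\omega$ satisfies
$$|\nabla b|=1,\qquad\Delta b=n-1 .$$

The gradient lines of $b$ are complete geodesics, along which its Hessian solves the Riccati equation for all time. The eigenvalues of the Hessian are therefore at most $\sqrt{1+\varepsilon}$. The $n-1$ eigenvalues on $\nabla b^\perp$ add up to $n-1$, so they are positive if $\varepsilon$ is small. A convex function with unit gradient on a Hadamard manifold is a Busemann function \cite[Lem.3.4]{BGS}.

The set of points at infinity whose Busemann functions have Laplacian $n-1$ is thus nonempty. It is closed and $\Gamma$-invariant, so it is the whole boundary. A closed negatively curved manifold whose horospheres all have the same constant mean curvature is locally symmetric, by the work of Foulon-Labourie \cite{FL}, Benoist-Foulon-Labourie \cite{BFL} and Besson-Courtois-Gallot \cite[Sec.9]{BCG95}. Since the curvature of $g_*$ is close to $-1$, it is constant. Hence $M$ admits a hyperbolic metric, contrary to hypothesis.
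\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{compactness}, applied to any minimizing sequence of maps. If $M$ is hyperbolic then $\Ent(M)=\SV(M)$ by \cite{BCG95}. If it is not, apply Theorem \ref{gap} with $Z=M$ and an arbitrary Riemannian metric. This gives $\Ent(M)\ge c_M\SV(M)>\SV(M)$, where $\SV(M)>0$ by part (1). The last assertion is Lemma \ref{examples}.
\end{proof}

\end{document}
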